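\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title{Small primitive values of linear and quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that every sufficiently large prime $p$ has two consecutive primitive roots below $\exp((\log\log p)^8)$. The same bound holds for the least $g$ at which two given non-proportional linear polynomials both take primitive values, and for the least $g$ at which a given quadratic polynomial of non-zero discriminant takes a value of order at least $(p-1)/2$. For these problems Weil's theorem gives $p^{1/2+\varepsilon}$. The proof uses the recent zero-free half-plane for Dirichlet $L$-functions.
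\end{abstract}

\section{Introduction}
Let $Q(m)=am^2+bm+c$. Booker, Cohen, Sutherland and Trudgian \cite{BCST} showed that, in every finite field of order greater than $211$ in which $a(b^2-4ac)\neq0$, some primitive root $g$ has $Q(g)$ primitive as well. The corresponding linear problem was resolved in \cite{COT}, and the case of consecutive primitive roots $g$, $g+1$ in a large field goes back to Carlitz \cite{Carlitz}. These arguments average over the whole field. Suppose now that the coefficients are fixed integers and that we work modulo a large prime $p$. How far must one search to find $g$?

For a single primitive root, Burgess \cite{Burgess} obtained the bound $p^{1/4+\varepsilon}$, and Shoup \cite{Shoup} obtained $O((\log p)^6)$ on the generalised Riemann hypothesis (GRH). Neither method applies directly to a pair, or to a value of $Q$, because $\chi_1(g)\chi_2(g+1)$ and $\chi(Q(g))$ are not multiplicative functions of $g$. One instead completes the character sums and appeals to Weil's theorem, which gives $p^{1/2+\varepsilon}$; see, for example, \cite{CZ}. To our knowledge no smaller exponent has been established for general $p$, even on GRH.\footnote{A preprint of Carella \cite{Carella} asserts the existence of small consecutive pairs by a different method. We have not verified it and do not use it.} We obtain a bound smaller than every power of $p$.

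\begin{thm}\label{linear}
Let $L_i(m)=a_im+b_i$ $(i=1,2)$ have integer coefficients with $a_1a_2(a_1b_2-a_2b_1)\neq0$. For every sufficiently large prime $p$ there is a positive integer
\begin{equation}\label{bound}
g\leq\exp\big((\log\log p)^8\big)
\end{equation}
such that $L_1(g)$ and $L_2(g)$ are both primitive roots modulo $p$.
\end{thm}

\begin{thm}\label{quadratic}
Let $a,b,c$ be integers with $a(b^2-4ac)\neq0$. For every sufficiently large prime $p$ there is a positive integer $g$ satisfying $(\ref{bound})$ such that $Q(g)$ has order $p-1$ or $(p-1)/2$ modulo $p$. If $Q$ is reducible over $\mathbb{Q}$, one may take $Q(g)$ to be a primitive root. If $c=0$, one may take both $g$ and $Q(g)$ to be primitive roots.
\end{thm}

Given the factorisation of $p-1$, one can therefore find consecutive primitive roots deterministically in quasi-polynomial time. The exponent $8$ cannot be replaced by $1$ for consecutive primitive roots, since the least quadratic non-residue is $\gg\log p\,\log\log\log p$ infinitely often \cite{GR}.

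Theorem \ref{quadratic} falls short in two respects. When $c\neq0$ we do not control the order of $g$ itself. When $Q$ is irreducible we cannot choose between the two orders. Thus, towards Sun's conjecture \cite{Sun} that some $g^2+1<p$ is a primitive root, we show for large $p$ that some such number is a primitive root or the square of one.

We use one recent result, from a preprint of OpenAI \cite{QRH}; see also \cite{Liu}.

\begin{thmA}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{thmA}

\noindent This enters only through Lemma \ref{primes}. A reader who prefers not to rely on it may read our theorems as consequences of GRH.

Our method comes from work on Chowla's conjecture. Tao \cite{Tao} dilated a correlation at $n,n+1$ to one at $n,n+q$ with $q\mid n$, and then removed the divisibility condition. Helfgott and Radziwi\l\l\ \cite{HR} did this by counting walks in a graph, and Pilatte \cite{Pilatte} introduced products of centred conditions. The ideas of padding the steps with extra prime factors, and of carrying lists of marked primes which seldom return once dropped, appear in \cite{Chowla,Dilation}; see the account of Lichtman \cite{Lichtman}. The weighted estimates in \cite{Lichtman} save any fixed power of $\log x$ in a sum of length $x$. To reach (\ref{bound}) we need to save $\exp(-(\log x)^{c})$, uniformly in the characters. The new feature is the use of two separate families of primes. Very small primes give the graph an enormous degree, and larger primes supply the cancellation. This allows the number of centred conditions to be a power of $\log x$, and it keeps the count of walks short.

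In \S\ref{sieve} we reduce both theorems to a character sum estimate, Theorem \ref{sums}. The two families of primes are introduced in \S\S\ref{small} and \ref{large}. We count walks in \S\ref{walks}, bound the sums left over in \S\ref{free}, and complete the proof in \S\ref{finish}.

\section{A sieve and its character sums}\label{sieve}
Write $\chi_0$ for the principal character modulo $p$ and $\E$ for an average. To prove existence we may weight the integers as we please, and our main estimate takes advantage of this.

\begin{thm}\label{sums}
Let $L_1,L_2,Q$ be as in Theorems $\ref{linear}$ and $\ref{quadratic}$. For all large $x$ there are probability measures $\mu_1,\mu_2$ on the integers in $[1,x]$ with the following properties. Let $p$ be any prime with $\exp((\log\log p)^3)\leq x\leq p$, and put $\eta=\exp(-(\log x)^{0.13})$. Then $p\nmid L_1(m)L_2(m)$ on the support of $\mu_1$, and $p\nmid Q(m)$ on the support of $\mu_2$. Moreover, for characters modulo $p$,
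\begin{align}
\Big|\sum_m\mu_1(m)\chi_1(L_1(m))\chi_2(L_2(m))\Big|&\leq\eta &&\text{if }(\chi_1,\chi_2)\neq(\chi_0,\chi_0),\label{sum1}\\
\Big|\sum_m\mu_2(m)\chi(Q(m))\Big|&\leq\eta &&\text{if }\chi^2\neq\chi_0.\label{sum2}
\end{align}
\end{thm}

With so large a saving, Brun's pure sieve is enough. Put $\lambda=\log\log p$.

\begin{lem}\label{brun}
Let $p$ be large and $n\leq4\log p$. Let $E_1,\dots,E_n$ be events, and let $\pi_i\in[0,1/2]$ satisfy $\sum\pi_i\leq3\log\lambda$. Suppose that each intersection $\bigcap_{i\in A}E_i$ has probability within $2\exp(-\lambda^{1.04})$ of $\prod_{i\in A}\pi_i$. Then with positive probability no $E_i$ occurs.
\end{lem}
\begin{proof}
Let $t$ be the least odd integer exceeding $30\log\lambda$. By the Bonferroni inequalities the probability is at least
\[
\prod_i(1-\pi_i)-\frac{(3\log\lambda)^{t+1}}{(t+1)!}-2(n+1)^t\exp(-\lambda^{1.04}).
\]
The first term is at least $\lambda^{-6}$ and the second is at most $\lambda^{-30}$. The third is negligible because $(n+1)^t=\exp(O(\lambda\log\lambda))$.
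\end{proof}

\begin{proof}[Deduction of Theorems \ref{linear} and \ref{quadratic}]
Take $x=\exp(\lambda^8)$, so that $\eta=\exp(-\lambda^{1.04})$. There are at most $2\log p$ primes $l\mid p-1$, and their reciprocals sum to at most $\log\lambda+O(1)$.

Choose $m$ according to $\mu_1$, and let $d_1,d_2$ divide $p-1$. By orthogonality and (\ref{sum1}), the probability that $L_i(m)$ is a $d_i$th power for both $i$ is within $\eta$ of $1/(d_1d_2)$. Applying Lemma \ref{brun} to the events that $L_i(m)$ is an $l$th power proves Theorem \ref{linear}. If $Q$ is reducible, write $Q=L_1L_2$ and use (\ref{sum1}) with $\chi_1=\chi_2$ in the same way. If $c=0$, use $\chi_1(m)\chi_2(Q(m))=(\chi_1\chi_2)(m)\chi_2(am+b)$.

For general $Q$ choose $m$ according to $\mu_2$. The Legendre symbol of $Q(m)$ takes some value $\epsilon$ with probability $\kappa\geq1/2$. Let $d\mid p-1$ be odd. The only characters not covered by (\ref{sum2}) are $\chi_0$ and the Legendre symbol. Hence the probability that the symbol is $\epsilon$ and $Q(m)$ is a $d$th power is within $\eta$ of $\kappa/d$. Likewise, if $\epsilon=1$ and $4\mid p-1$, the probability that $Q(m)$ is a $4d$th power is within $\eta$ of $\kappa/(2d)$.

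Now condition on the symbol being $\epsilon$. Apply Lemma \ref{brun} to the events that $Q(m)$ is an $l$th power for odd $l\mid p-1$, together with the event that it is a fourth power if $\epsilon=1$ and $4\mid p-1$. A value avoiding all these events generates a subgroup of index $1$ or $2$.
\end{proof}

It remains to prove Theorem \ref{sums}. Fix integers $W\geq1$ and $h\neq0$, to be chosen in \S\ref{finish}. Implied constants may depend on these and on the polynomials, and $o(1)$ refers to $x\to\infty$, uniformly in $p$. Put
\begin{gather*}
j=\lfloor(\log x)^{0.131}\rfloor,\qquad J=\lfloor j^{1.01}\rfloor,\qquad z=j^{3.1},\\
y=\exp(j^{3.2}),\qquad N=2\lfloor j^{3.3}\rfloor,\qquad X=\lceil\exp(j^{7.6})\rceil.
\end{gather*}
The hypotheses of Theorem \ref{sums} give $X^7<x\leq p$ and $\log p=y^{o(1)}$. The letter $\ell$ always denotes a prime.

\begin{lem}\label{primes}
Let $\chi\neq\chi_0$ be a character modulo $p$, let $\chi'$ be a character of modulus at most $X$, and let $|t|\leq X^3$. Then $\sum\chi(\ell)\chi'(\ell)\ell^{it}\ll y^{9/10}$, where $\ell$ runs over any subinterval of $(y,2y]$.
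\end{lem}
\begin{proof}
Since $X<p$, the character $\chi\chi'$ is non-principal. By Theorem A and the usual contour integration, its twisted sum against the von Mangoldt function up to any point of $[y,2y]$ is $O(y^{7/8}(\log p)^3)$. Discard prime powers and sum by parts.
\end{proof}

\section{Introducing the small primes}\label{small}
We first construct a periodic weighted graph in which $n$ is joined to $n+td$ for very many divisors $d$ of $n$. No expansion is required of it.

\begin{lem}\label{gadget}
There is a square-free $P\leq e^z$, all of whose prime factors exceed $z$ and are $1$ modulo $W$, with the following property. There are a function $\nu:\Z\to[0,P]$, of period $P$ and mean at most $1$, and weights $w_t(n,d)\geq0$, defined for $(t,P)=1$ and $d\mid P$ and depending on $t,n$ only modulo $P$, such that
\begin{enumerate}
\item[(i)] $w_t(n,d)=0$ unless $d\mid n$;
\item[(ii)] $\sum_dw_t(n,d)\leq\nu(n)$ and $\sum_dw_t(n-td,d)\leq\nu(n)$;
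\item[(iii)] every term of the two sums in \textup{(ii)} is at most $2^{-J}\nu(n)$;
\item[(iv)] the mean over $n$ of $\sum_dw_t(n,d)$ is at least $1/16$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $K=\lfloor z/(J\log^2z)\rfloor$, so that $JK/z\to0$ and $Jz/K^2\to0$. Choose $J$ disjoint classes, each consisting of $2K$ primes in $(z,2z]$ that are $1$ modulo $W$. Let $P$ be the product of all these primes; then $P\leq e^z$.

Call $\Lambda\mid P$ a \emph{half} if it has exactly $K$ prime factors in each class, and let $M$ be the number of halves. Set $\nu(n)=\Lambda/M$ if $\Lambda=(n,P)$ is a half, and $\nu(n)=0$ otherwise. The mean of $\nu$ is at most $1$. As $\nu$ is invariant under multiplication by units, it suffices to construct $w_1$ and to put $w_t(n,d)=w_1(\bar tn,d)$, where $t\bar t\equiv1\pmod P$.

An \emph{exchange} for a half $\Lambda$ is a pair $(u,v)$, where $u\mid\Lambda$, $v\mid P/\Lambda$, and each of $u,v$ has exactly one prime factor in each class. There are $K^{2J}$ exchanges. Define
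\[
Z_\Lambda(n)=K^{-2J}\sum_{(u,v)}v\,1_{v\mid n+\Lambda/u}.
\]
Let $n$ be a uniformly chosen multiple of $\Lambda$ modulo $P$. Two exchanges $(u,v)$ and $(u',v')$ impose compatible conditions on $n$ exactly when $\gcd(v,v')$ divides $u-u'$. Averaging over $v,v'$ one class at a time, we find that
\[
\E Z_\Lambda(n)^2\leq\E_{u,u'}\prod_{\text{classes}}\Big(1+K^{-2}\sum_{\substack{\ell\text{ in the class}\\ \ell\nmid\Lambda,\ \ell\mid u-u'}}\ell\Big).
\]
If $u\neq u'$ then $u-u'$ has at most $2J$ prime factors exceeding $z$. Hence
\begin{equation}\label{second}
\E Z_\Lambda(n)^2\leq\exp(4Jz/K^2)+K^{-J}(1+2z/K)^J=1+o(1).
\end{equation}

Suppose that $\Lambda=(n,P)$ is a half, that $(u,v)$ is an exchange for it, that $d=\Lambda/u$, and that $(n+d,P)=dv$. Suppose also that $Z_{du}(n)\leq8$ and $Z_{dv}(-n-d)\leq8$. In this case put
\[
w_1(n,d)=\frac{duv}{8MK^{2J}},
\]
and in all other cases put $w_1(n,d)=0$. Property (i) is clear. Property (ii) follows from the two bounds on $Z$, and (iii) holds because $u,v\leq(2z)^J$ and $2z/K^2\leq1/2$.

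For (iv), choose $(\Lambda,u,v)$ uniformly, put $d=\Lambda/u$, and choose $n$ uniformly modulo $P$ subject to $\Lambda\mid n$ and $v\mid n+d$. The mean in (iv) is one eighth of the probability that all the conditions above hold. The two conditions on greatest common divisors fail with probability $O(JK/z)=o(1)$. Given $\Lambda$, the law of $n$ has density $Z_\Lambda$ relative to the uniform law on multiples of $\Lambda$. So, by (\ref{second}), $Z_\Lambda(n)>8$ with probability at most $1/8+o(1)$. The symmetry $(\Lambda,u,v,n)\mapsto(dv,v,u,-n-d)$ gives the same bound for the last condition. The required probability thus exceeds $1/2$.
\end{proof}

\section{Adding the large primes}\label{large}
Put $k=2^{11}$ and $S=2jk$, and write $[j]=\{1,\dots,j\}$. A \emph{cell} is a pair $c=(s,i)\in[j]\times[k]$. Each cell contains two \emph{slots}, so there are $S$ slots in all. Divide $(y,2y]$ into $S$ equal intervals, one for each slot $\sigma$, and let $\cP_\sigma$ be the set of primes $\ell\equiv1\pmod W$ in the corresponding interval. We call these primes \emph{marks}. The prime number theorem for progressions gives $|\cP_\sigma|\geq y/j^5$. Let $\cQ_c$ be the set of products of two marks, one from each slot of $c$. Put
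\[
\xi_r(n)=r\,1_{r\mid n},\qquad V_\sigma(n)=\E_{\ell\in\cP_\sigma}\xi_\ell(n),\qquad V_c(n)=\E_{r\in\cQ_c}\xi_r(n)=\prod_{\sigma\text{ in }c}V_\sigma(n).
\]
All these functions have mean $1$.

Independently for each $s\in[j]$, choose an index $i_s\in[k]$ and then $q_s\in\cQ_{(s,i_s)}$, both uniformly. Let $q=q_1\cdots q_j$. Given $R\subseteq[j]$, call the cells $(s,i_s)$ with $s\in R$ \emph{kept}, and put
\[
q_R=\prod_{s\in R}q_s,\qquad V^R=\prod_{c\text{ not kept}}V_c.
\]
Let $I$ be any interval of $X$ consecutive integers, let $\psi$ be a character modulo $p$, and let $F,G:\Z\to\mathbb{C}$ be bounded by $1$. Writing $n'=n+hdq$, define
\begin{equation}\label{BR}
B_R=\E\sum_{d\mid P}\psi(dq)\sum_{n\in I}w_{hq}(n,d)\,\xi_{q_R}(n)\,V^R(n)V^R(n')\,F(n)G(n').
\end{equation}
Only terms with $dq\mid n$ contribute to $B_{[j]}$, and this is the sum we wish to bound. In every other $B_R$, some $q_s$ is free of any divisibility condition, and Fourier analysis will apply. The next theorem links the two kinds of sum.

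\begin{thm}\label{decouple}
Uniformly in $I,\psi,F,G$, we have $\sum_{R\subseteq[j]}(-1)^{|R|}B_R\ll2^{-j/3}X$.
\end{thm}

Put $H=|h|P(2y)^{2j}$, so that $|n'-n|\leq H=\exp(O(j^{4.2}))$. Let $I'$ be the set of integers within $H$ of $I$.

We shall repeatedly use the following observation. If the period and the maximum modulus of a function are both $X^{o(1)}$, then its sum over an interval is its mean times the length, with error $X^{o(1)}$. We apply this term by term, after expanding the averages over marks. For example,
\begin{equation}\label{mass}
\sum_{n\in I'}\nu(n)\prod_cV_c(n)\ll X.
\end{equation}

\section{A count of walks}\label{walks}
This section proves Theorem \ref{decouple}.

\subsection{The operator}
A \emph{list} is a tuple $\mathbf r=(r_c)$ with $r_c\in\cQ_c$ for every cell. A \emph{state} is a pair $(n,\mathbf r)$. Its mass is $\nu(n)\prod_c\xi_{r_c}(n)$ divided by the number of lists, and we discard states of mass zero.

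A \emph{forward step} from $(n,\mathbf r)$ is made as follows. Choose $R$ and the indices $i_s$. For $s\in R$ put $q_s=r_{(s,i_s)}$, and for $s\notin R$ choose $q_s\in\cQ_{(s,i_s)}$. Choose $d\mid P$ and move to $n'=n+hdq$. The new list $\mathbf r'$ agrees with $\mathbf r$ in the kept cells and has freshly chosen entries in all the others. The weight of the step is
\[
(-1)^{|R|}\,\psi(dq)\,\frac{w_{hq}(n,d)}{\nu(n)}\prod_{c\text{ not kept}}\xi_{r'_c}(n').
\]
A \emph{backward step} is the same, except that $n'=n-hdq$ and the weight contains $\overline{\psi}(dq)$ and $w_{hq}(n',d)$. In either case we call the quotient $w/\nu$ the \emph{ratio} of the step.

For a function $f$ on states, let $Af(n,\mathbf r)$ be the weight of a forward step times $f(n',\mathbf r')$, summed over $R$ and $d$ and averaged over the other choices. A kept entry divides $q$, so it divides $n$ if and only if it divides $n'$. It follows that steps of non-zero weight lead to states of positive mass. It also follows that, in the $L^2$ space defined by the masses, the adjoint $A^*$ is given by backward steps. The operator $A$ is bounded, since it is periodic in $n$ and moves $n$ by at most $H$.

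Regard functions of $n$ as functions on states, and put $f=\overline F1_I$. The sum in Theorem \ref{decouple} equals $\langle A(G1_{I'}),f\rangle$. By (\ref{mass}), Cauchy--Schwarz, and H\"older's inequality for the spectral measure of $AA^*$, this is
\begin{equation}\label{holder}
\ll X^{1/2}\|A^*f\|\ll X^{1-1/N}\big\langle(AA^*)^{N/2}f,f\big\rangle^{1/N}.
\end{equation}
Expand the last inner product over walks of $N$ steps, alternately forward and backward. It takes the form
\[
\sum_{n\in I}\ \sum_{|\Delta|\leq NH}K(n,\Delta)f(n+\Delta)\overline{f(n)},
\]
where $K(n,\Delta)$ is the total weight of walks from $n$ to $n+\Delta$, including the mass of the initial state. We shall prove that, for every $\Delta$,
\begin{equation}\label{goal}
\frac1X\sum_{n\in I}|K(n,\Delta)|^2\ll y\,2^{-jN}.
\end{equation}
Then (\ref{holder}) is $\ll X(NHy)^{1/N}2^{-j/2}$. Since $(NHy)^{1/N}=\exp(O(j^{0.9}))$, Theorem \ref{decouple} follows.

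\subsection{Pairs of walks}
Expand $|K(n,\Delta)|^2$ over pairs of walks starting at $n$. Number the steps $t=1,\dots,2N$, with the first walk preceding the second. A pair is specified by the indices $i_{s,t}$, the sets $R_t$, the divisors $d_t$, and a collection of \emph{labels}, each a mark chosen independently and uniformly from its slot. Labels are of two kinds.
\begin{itemize}
\item An \emph{attached} label $\ell$ is placed in a list, either at the start of a walk or by a step. It carries the factor $\xi_\ell$, evaluated at the position where it is placed.
\item A \emph{free} label is a prime factor of some $q_{s,t}$ with $s\notin R_t$. It carries no factor.
\end{itemize}
The weight of the pair is the product of $\nu(n)^2$, the $2N$ ratios, the factors of the attached labels, the signs $(-1)^{|R_t|}$, and a number of modulus at most $1$. This last number depends only on the $d_t$ and $q_{s,t}$. It accounts for $\psi$ and for the condition that both walks end at $n+\Delta$. Weights are summed over the $R_t$ and $d_t$, and averaged over indices and labels. A ratio with zero denominator is read as zero.

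For fixed choices, the period and the size of the weight are at most $P^2(2y)^{(2N+2)S}=\exp(O(j^{7.5}))=X^{o(1)}$. There are $X^{o(1)}$ choices of the $R_t$ and $d_t$. We may therefore replace the average in (\ref{goal}) by the mean over a full period, at an acceptable cost of $X^{-1+o(1)}$. From now on the residues of $n$ modulo $P$ and modulo the various marks are uniform and independent.

A \emph{scheme} consists of a choice of the indices and the sets $R_t$, together with a decision, for each attached label, either to retain its factor or to replace it by $1$. The \emph{size} of a scheme is the product of $\nu(n)^2$, the ratios and the retained factors, summed over the $d_t$ and averaged over $n$ and the labels. Call a step \emph{repetitive} if it attaches a prime that has been attached before, in either walk.

\begin{lem}\label{repeat}
For any scheme and any set $\cT$ of steps, the part of the size in which every step of $\cT$ is repetitive is at most $y\,2^{2N}2^{-J|\cT|/2}$.
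\end{lem}
\begin{proof}
Reveal $n$ modulo $P$, and then reveal the choices in order. When a prime $\ell$ is first attached, reveal $n$ modulo $\ell$, and thereafter call $\ell$ \emph{old}. Each slot has at most $3N$ old primes. We bound the contribution of one step, uniformly in everything revealed before it.

The step first chooses its free labels, which determines $q$. It then chooses $d$ and arrives at a position $n'$. By Lemma \ref{gadget}, the ratios for the various $d$ have sum at most $1$, and each is at most $2^{-J}$. Finally the step attaches a label in each slot $\sigma$ that is not in a kept cell. The primes of $\cP_\sigma$ that are not old contribute at most $1$ on average, because $\xi_\ell$ has mean $1$. The old primes contribute at most
\[
\beta_\sigma=\frac1{|\cP_\sigma|}\sum_{\ell\in\cP_\sigma\text{ old}}\max(1,\xi_\ell(n')).
\]
Let $\delta$ be the average over the free labels of $\sum_d(\text{ratio})\big(\prod_\sigma(1+\beta_\sigma)-1\big)$. The step contributes at most $1+\delta$ in all, and at most $\delta$ if it is required to be repetitive.

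We always have $1+\beta_\sigma\leq1+6Nj^5\leq j^9$. If no old prime of $\cP_\sigma$ divides $n'$, then $\beta_\sigma\leq3Nj^5/y$. Now consider an old prime $\ell$ outside the kept cells. It divides $q$ only if it equals a free label of this step, which has probability at most $j^5/y$. Otherwise $\ell\mid n'$ for at most one $d$, since $\ell\nmid hq$ and $d\leq P<\ell$. Therefore
\[
\delta\leq3NS\big(2^{-J}+j^5/y\big)j^{9S}+\big((1+3Nj^5/y)^S-1\big)\leq2^{-J/2},
\]
where we have used $S\log j=o(J)$.

In the same way, the two initial lists contribute at most $1$ and $j^{9S}$. Since $\nu(n)^2j^{9S}\leq y$, multiplying the bounds proves the lemma.
\end{proof}

\subsection{Cancellation}
Call $(s,t)$ \emph{isolated} if $i_{s,t}$ differs from both $i_{s,t-1}$ and $i_{s,t+1}$, ignoring neighbours that do not lie in the same walk. There are $2jN$ pairs $(s,t)$. We divide the choices of indices into two cases.

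\medskip\noindent\emph{Fewer than $jN$ pairs are isolated.} Then at least $jN/2$ non-isolated pairs have $t$ of the same parity. Given the indices of the other parity, the $jN$ pairs of this parity are non-isolated independently, each with probability at most $2/k=2^{-10}$. So this case has probability at most $2\cdot2^{jN}2^{-5jN}$. There are $2^{2jN}$ choices of the $R_t$. By Lemma \ref{repeat} with $\cT$ empty, the contribution to (\ref{goal}) is at most $2y\,2^{2N}2^{-2jN}$, which is acceptable.

\medskip\noindent\emph{At least $jN$ pairs are isolated.} Fix the indices and consider an isolated pair $(s,t)$. Let $c=(s,i_{s,t})$, and let step $t$ go from $n_-$ to $n_+$. Whatever the sets $R_{t\pm1}$ may be, the entry in cell $c$ is freshly attached at $n_-$, and the entry there at $n_+$ is never used again. Hence $q_{s,t}$ is an independent uniform element of $\cQ_c$, whether or not $s\in R_t$. Apart from the sign and the factors carried by these entries, nothing in the weight depends on which alternative holds. Adding the two alternatives produces the factor
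\begin{equation}\label{centred}
\E_{r,r'\in\cQ_c}\,\xi_r(n_-)\xi_{r'}(n_+)-\xi_{q_{s,t}}(n_-).
\end{equation}
Different isolated pairs involve different labels, so we may do this for all of them at once.

In (\ref{centred}) write $\xi_\ell=1+\xi^\circ_\ell$ for each label, and expand. The constant terms cancel. There remain $15+3=18$ terms, each a product of between one and four factors $\xi_\ell^\circ$. Call the labels carrying these factors \emph{active}. Every term of the full expansion has at least $jN$ active labels.

Since $\xi^\circ_\ell$ has mean zero, the mean over $n$ vanishes unless each active label has the same value as some other attached label. In a set of two or more equal labels, at least half repeat an earlier value. So at least $jN/2$ attached labels repeat an earlier value. A step attaches at most $S$ labels, and so does the start of the second walk. Thus at least $jN/(2S)-1\geq N/(5k)$ steps are repetitive.

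Only now do we take absolute values, using $|\xi_\ell^\circ|\leq1+\xi_\ell$. This leads to at most $(18\cdot2^4)^{2jN}\leq2^{18jN}$ schemes. There are at most $2^{2N}$ choices for the set of repetitive steps. By Lemma \ref{repeat} the contribution to (\ref{goal}) is at most
\[
2^{18jN}\cdot2^{2N}\cdot y\,2^{2N}2^{-JN/(10k)}\leq y\,2^{-jN},
\]
because $J/j\to\infty$. This proves (\ref{goal}), and with it Theorem \ref{decouple}.\qed

\section{Sums with a free shift}\label{free}
We now bound $B_R$ for $R\neq[j]$. If at most $j^8$ marks divide $n$, then any product $V$ of distinct functions $V_\sigma$ satisfies
\begin{equation}\label{few}
V(n)\leq(2j^{13})^S=y^{o(1)}.
\end{equation}
In particular this holds for $1\leq n\leq4X$.

The first lemma is an easy case of the method of Matom\"aki and Radziwi\l\l\ \cite{MR}: the weight supplies a prime factor, and Lemma \ref{primes} handles every frequency at once.

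\begin{lem}\label{short}
Let $\chi\neq\chi_0$, and let $V$ be a product of distinct functions $V_\sigma$, one of which is $V_{\sigma_0}$. Let $b\leq X^{1/10}$ be a positive integer with no prime factor in $\cP_{\sigma_0}$. Let $X^{1/2}\leq X_1\leq X$ and $L=\lfloor y^{3/2}\rfloor$. Then
\[
\sum_{X_1/2\leq n\leq3X_1}\Big|\frac1L\sum_{v=1}^L(\chi V)(n+vb)\Big|^2\ll X_1\,y^{-1/5+o(1)}.
\]
\end{lem}
\begin{proof}
Let $g_0$ be the function $\chi V$ with the factor $V_{\sigma_0}$ omitted, restricted to $1\leq n\leq4X_1/y$. Put
\[
g(n)=\sum_{\ell\in\cP_{\sigma_0},\ \ell\mid n}c_\ell\,g_0(n/\ell),\qquad c_\ell=\frac{\ell\chi(\ell)}{|\cP_{\sigma_0}|}.
\]
Then $g=\chi V$ on $[1,4X_1]$. Put $T=X_1/(by^{5/4})$. For real $u>0$ and $a\in\Z/b\Z$, define
\[
M(u,a)=\sum_{\substack{u<n\leq ue^{1/T}\\ n\equiv a\ (\mathrm{mod}\ b)}}g(n),
\]
and define $M_0$ in the same way from $g_0$. Then
\begin{equation}\label{conv}
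M(u,a)=\sum_\ell c_\ell\,M_0(u/\ell,\,a\ell^{-1}).
\end{equation}
Use the norm $\|M\|^2=\sum_a\int_0^\infty|M(u,a)|^2\,du/u$. The sum defining $M_0$ has $O(y^{1/4})$ terms, and it is empty unless $1/e\leq u\leq X$. Hence $\|M_0\|^2\ll by^{1/2+o(1)}$ by (\ref{few}).

Take the Mellin transform in $u$, and decompose the functions on $\Z/b\Z$ into eigenspaces for the action of $(\Z/b\Z)^\times$. Then (\ref{conv}) becomes multiplication by $\sum_\ell c_\ell\chi'(\ell)\ell^{-it}$, with $\chi'$ a character modulo $b$. For $|t|\leq X^3$ this multiplier is $\ll y^{9/10+o(1)}$, by Lemma \ref{primes}, partial summation and orthogonality modulo $W$. For $|t|>X^3$ it is at most $2y$, while the Mellin transform of $M_0(\cdot,a)$ is $O(X/|t|)$. Plancherel's theorem gives
\begin{equation}\label{Mnorm}
\|M\|^2\ll by^{5/2-1/5+o(1)}.
\end{equation}

For $X_1/2\leq n\leq3X_1$, comparing the coefficient of each $g(m)$ on the two sides shows that
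\[
\sum_{v=1}^Lg(n+vb)=T\int_n^{n+Lb}M(u,n)\,\frac{du}u+O(y^{5/4+o(1)}).
\]
Indeed, the coefficients differ only for $O(y^{5/4})$ values of $m$ near the endpoints. Apply Cauchy--Schwarz and sum over $n$, noting that each pair $(u,a)$ arises from at most $L$ values of $n$. The sum in the lemma is then
\[
\ll T^2bX_1^{-1}\|M\|^2+X_1y^{-1/2+o(1)},
\]
and (\ref{Mnorm}) completes the proof.
\end{proof}

\begin{lem}\label{rest}
Suppose that no $n\in I'$ is divisible by more than $j^8$ marks. Suppose also that either
\begin{enumerate}
\item[(a)] $\psi\neq\chi_0$, or
\item[(b)] $I=(X,2X]$ and $G$ is a character $\chi\neq\chi_0$ modulo $p$.
\end{enumerate}
Then $B_R\ll Xy^{-1/300}$ for every $R\neq[j]$.
\end{lem}
\begin{proof}
Choose $s_0\notin R$ and write $q_{s_0}=\ell_1\ell_2$. Fix the indices, the other $q_s$, and $d$, and put $D=hdq/q_{s_0}$. Fix also the classes of $n,\ell_1,\ell_2$ modulo $P$, so that $w_{hq}(n,d)$ is a constant not exceeding $P$. These reductions cost a factor $P^5=y^{o(1)}$.

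Let $F_1$ be $F\xi_{q_R}^{1/2}V^R$ restricted to $I$ and to the chosen class. Let $G_1$ be $G\xi_{q_R}^{1/2}V^R$ restricted to $I'$. By (\ref{few}), both $\sum|F_1|^2$ and $\sum|G_1|^2$ are $\ll Xy^{o(1)}$. Write $e(\theta)=e^{2\pi i\theta}$ and $\widehat G_1(\alpha)=\sum G_1(n)e(-n\alpha)$, and similarly for $F_1$. Since $q_R\mid D$, what remains of (\ref{BR}) is
\begin{equation}\label{circle}
\int_0^1\widehat F_1(-\alpha)\widehat G_1(\alpha)\Phi(D\alpha)\,d\alpha,\qquad
\Phi(\theta)=\E_{\ell_1,\ell_2}\,\gamma(\ell_1,\ell_2)\psi(\ell_1\ell_2)e(\theta\ell_1\ell_2),
\end{equation}
where $\gamma$ is the indicator of the chosen classes.

Put $Y=y^{1/100}$. Call $\theta$ \emph{major} if, for some positive integer $v\leq Y$, the number $v\theta$ is within $Y/y^2$ of an integer. Any other $\theta$ has a Dirichlet approximation with denominator $v$ between $Y$ and $y^2/Y$. Vinogradov's bilinear estimate \cite[Ch.~13]{IK} then gives
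\[
\Phi(\theta)\ll y^{o(1)}\big(v^{-1}+y^{-1}+vy^{-2}\big)^{1/2}\ll y^{-1/200+o(1)}.
\]
By Parseval's identity, such $\theta=D\alpha$ contribute $\ll Xy^{-1/200+o(1)}$ to (\ref{circle}).

Suppose that (a) holds and that $\theta$ is major. Write $\theta=u/v+\beta$ with $v\leq Y$ and $|\beta|\leq Y/y^2$. Fix $\ell_2$ and split $\ell_1$ into classes modulo $vPW$. Lemma \ref{primes}, orthogonality and partial summation give $\Phi(\theta)\ll Y^2y^{-1/10+o(1)}$. This is more than enough.

Suppose that (b) holds, and let $v\leq Y$. If $vD\alpha$ is within $Y/y^2$ of an integer, then $|L^{-1}\sum_{u=1}^Le(uv|D|\alpha)|\geq1/2$. So the integral of $|\widehat G_1|^2$ over such $\alpha$ is at most
\[
4\sum_n\Big|\frac1L\sum_{u=1}^LG_1(n+uv|D|)\Big|^2.
\]
Only multiples of $q_R$ contribute, and $G_1(q_Rn)=q_R^{1/2}\chi(q_R)(\chi V^R)(n)$ for $q_Rn\in I'$. Apply Lemma \ref{short} with $X_1=X/q_R$, with $b=v|D|/q_R$, and with $\sigma_0$ a slot of the cell $(s_0,1)$. The cut-off to $I'$ affects only $X^{o(1)}$ terms. The last display is therefore $\ll Xy^{-1/5+o(1)}$.

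Sum over $v\leq Y$, and use Cauchy--Schwarz and $|\Phi|\leq1$. The major $\theta$ contribute $\ll XY^{1/2}y^{-1/10+o(1)}$ to (\ref{circle}), and the lemma follows.
\end{proof}

\section{Completion of the proof}\label{finish}
Under the hypotheses of Lemma \ref{rest}, that lemma and Theorem \ref{decouple} give
\begin{equation}\label{final}
B_{[j]}\ll2^{-j/3}X+2^jXy^{-1/300}\ll2^{-j/3}X.
\end{equation}

On the other hand, take $\psi=\chi_0$, take $G=1$, and let $F$ be the indicator of a class modulo $W$. All the terms of $B_{[j]}$ are then non-negative. For a slot $\sigma$ outside the kept cells, no prime of $\cP_\sigma$ divides $hdq$, so $V_\sigma(n)V_\sigma(n')$ has mean $1-1/|\cP_\sigma|$. The Chinese remainder theorem and Lemma \ref{gadget}(iv) show that
\[
B_{[j]}\geq(1+o(1))\frac{X}{16W}.
\]
Normalising the terms of this sum gives a probability distribution on pairs $(n,D)$, where now $D=dq$. It does not depend on $p$. On its support, $n$ lies in $I$ and in the chosen class, $D$ is square-free, $D\mid n$, $D\equiv1\pmod W$ and $D\leq H$.

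Suppose that $F$ is supported on the chosen class and that the hypotheses of Lemma \ref{rest} hold. Then (\ref{final}) says that, for large $x$,
\begin{equation}\label{average}
\big|\E\,\psi(D)F(n)G(n+hD)\big|\leq\eta.
\end{equation}
We apply this twice. Changing the sign of a polynomial does not affect Theorem \ref{sums}, so we may assume that $a_1,a_2,a>0$.

\subsection{Two linear polynomials}
Take $W=a_1a_2$, $h=a_1b_2-a_2b_1$, $I=(X,2X]$, and the class $a_2b_1$ modulo $W$. Then $m=(n/D-a_2b_1)/W$ is an integer in $[1,2X]$, and
\[
n=Da_2L_1(m),\qquad n+hD=Da_1L_2(m).
\]
Let $\mu_1$ be the distribution of $m$. On its support $0<L_i(m)<p$.

Let $F$ be $\chi_1$ restricted to the class, let $G=\chi_2$, and let $\psi=\overline{\chi_1\chi_2}$. Then
\[
\psi(D)F(n)G(n+hD)=\chi_1(a_2)\chi_2(a_1)\,\chi_1(L_1(m))\chi_2(L_2(m)).
\]
If $\chi_1\chi_2\neq\chi_0$ we are in case (a) of Lemma \ref{rest}. Otherwise $\chi_2\neq\chi_0$, and we are in case (b). Thus (\ref{average}) gives (\ref{sum1}).

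\subsection{A quadratic polynomial}
Take $W=4a|b^2-4ac|$ and $h=1$. Put $Q^*(u)=u^2+bu+ac$, so that $Q^*(am)=aQ(m)$. By quadratic reciprocity, $Q^*$ has a root modulo every prime $\ell\equiv1\pmod W$. Choose an integer $\rho$ such that $Q^*(\rho)$ is divisible by $P$ and by every mark.

Take $I=(X-\rho,2X-\rho]$ and the class $-\rho$ modulo $W$, and write $u=n+\rho$. For $n\in I'$, each mark dividing $n$ divides $Q^*(u)$, which is a positive integer below $X^3$. So fewer than $j^8$ marks divide $n$.

On the support of our distribution, both $D$ and $a$ divide $Q^*(u)$, they are coprime, and $a\mid u$. Hence $m=(u+Q^*(u)/D)/a$ is an integer in $[1,X^3]$. Let $\mu_2$ be its distribution. On its support $0<Q(m)<p$. We use the classical composition identity
\begin{equation}\label{compose}
Q^*(u)\,Q^*(u+D)=D^2\,Q^*\!\Big(u+\frac{Q^*(u)}D\Big)=aD^2Q(m);
\end{equation}
identities of this kind are applied to the Liouville function in \cite{Ter}.

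Let $G(n)=\chi(Q^*(n+\rho))$, let $F$ be its restriction to the class, and let $\psi=\overline\chi^2$. By (\ref{compose}),
\[
\psi(D)F(n)G(n+D)=\chi(a)\chi(Q(m)).
\]
If $\chi^2\neq\chi_0$ we are in case (a) of Lemma \ref{rest}, and (\ref{average}) gives (\ref{sum2}). This proves Theorem \ref{sums}, and hence Theorems \ref{linear} and \ref{quadratic}.\qed

\medskip
The Legendre symbol does not see the factor $D^2$ in (\ref{compose}). This is why two possible orders remain in Theorem \ref{quadratic} when $Q$ is irreducible.

\end{document}
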